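\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,color}
\definecolor{shadecolor}{rgb}{0.93,0.93,0.93}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathbb J}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\mathrm{Ai}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\osc}{osc}
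\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Universality of the matrix Airy and Bessel functions\\[3pt] for all $\beta$, under local assumptions at the edge}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that averages of products, ratios and complex powers of characteristic polynomials of $\beta$-ensembles have universal limits at soft and hard edges, for every $\beta>0$. For products, the limits are the $\beta$-deformed matrix Airy and Bessel functions, as predicted by Desrosiers and Liu. This extends theorems of Bertola and Cafasso on $\beta=2$, analytic potentials and an even number of factors.

\noindent The potential need only be H\"older continuous, with a one-term expansion at the edge for itself and for its equilibrium measure. At the soft edge the order $3/2+\eps$ of this expansion cannot be lowered to $3/2$. Universality of the extreme eigenvalues follows under the same assumptions.
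\end{abstract}

\section{Introduction}

Near an edge of its spectrum, a large random matrix is expected to forget almost everything about the model it was drawn from. Only the strength $\beta$ of the repulsion, and the way in which the density of states ends, should matter. This paper concerns that prediction for averages of characteristic polynomials.

Let $\beta>0$ and consider $N$ points with the probability density
\begin{equation}\label{ens}
\frac1{N!\,Z_N}\prod_{j<l}|\lambda_j-\lambda_l|^\beta\prod_{j=1}^N\lambda_j^\nu\, e^{-\frac{\beta n}2V(\lambda_j)},\qquad \lambda_j\in\J,
\end{equation}
in the following two situations.
\begin{itemize}
\item \underline{Soft Edge Case:} $\J=\R$ and $\nu=0$.
\item \underline{Hard Edge Case:} $\J=[0,\infty)$ and $\nu>-1$.
\end{itemize}
Brackets $\langle\cdot\rangle$ denote averages, $\det(\xi-M)=\prod_j(\xi-\lambda_j)$, and $N=n$ unless we say otherwise. The parameter $n$ in the weight stays fixed when $N$ varies. For $\beta=2$ one has $Z_N=h_0\cdots h_{N-1}$, where the $h_j$ are the squared norms of the monic orthogonal polynomials.

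For $\beta=2$ the averages are finite determinants. Their scaling limits were studied in \cite{BH,SF,AF,Van}, and Pfaffian analogues for $\beta=1,4$ are in \cite{BS}. Bertola and Cafasso \cite{BC} proved that, for a regular real analytic potential and $\beta=2$, the average of an even number of characteristic polynomials tends to Kontsevich's matrix Airy function \cite{Kon} at a soft edge, and to a matrix Bessel function at a hard edge. For general $\beta$, Desrosiers and Liu \cite{DL} computed the limits of products in the classical ensembles and conjectured that they are universal. Lambert and Paquette \cite{LP} found the limit in law of the Gaussian characteristic polynomial at the edge.

More is known about the eigenvalues themselves. Soft edge universality holds for $\beta\ge1$ and regular one-cut $C^4$ potentials \cite{BEY}. For all $\beta>0$ it holds for uniformly convex polynomials \cite{KRV}, for smooth regular one-cut potentials \cite{BFG}, and for regular analytic multi-cut potentials \cite{Bek}. Recently Bourgade and Huang \cite{BoH} characterized the limiting process by its loop equations when $\beta$ is rational, using balanced ratios with exponents $1$ and $-\beta/2$. At the hard edge, Rider and Waters \cite{RW} proved universality for $\beta\geq1$ and polynomials $V$ such that $V(x^2)$ is uniformly convex. All these results assume smoothness of $V$ and regularity of the equilibrium measure on the whole support.

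We have two aims. The first is to prove the edge conjectures of \cite{DL}, together with their extension to arbitrary exponents. The second is to do so with no assumption on the equilibrium measure away from the edge.

Throughout, \emph{$V$ is locally H\"older continuous on $\J$, with some positive exponent, and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$}. The equilibrium measure $\mu$ then has compact support $\cS$, its potential $g(z)=\int\log|z-y|\,\mu(\dd y)$ is continuous on $\C$, and for some constant $\ell$
\begin{equation}\label{EL}
\phi:=V-2g-\ell\ge0\ \text{ on }\J,\qquad \phi=0\ \text{ on }\cS;
\end{equation}
see \cite[Ch.~I]{ST}.

\begin{definition}\label{def}
Let $0<\eps<1/2$. In the soft edge case, $a$ is a \emph{regular edge} if $\mu((a,a+\delta])=0$ for some $\delta>0$ and, for some $C_V>0$ and $v\in\R$, as $x\downarrow0$,
\begin{equation}\label{soft}
\mu([a-x,a])=\tfrac{2}{3\pi}(C_Vx)^{3/2}+O(x^{3/2+\eps}),\qquad V(a\pm x)=V(a)\pm vx+O(x^{3/2+\eps}).
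\end{equation}
We then put $s=C_Vn^{2/3}$. In the hard edge case, $a=0$ is a \emph{regular edge} if for some $C_V>0$
\begin{equation}\label{hard}
\mu([0,x])=\tfrac2\pi(C_Vx)^{1/2}+O(x^{1/2+\eps}),\qquad V(x)=V(0)+O(x^{1/2+\eps}).
\end{equation}
We then put $s=C_Vn^2$ and $v=0$.
\end{definition}

The potentials of \cite{BC} satisfy these conditions. So do potentials with infinitely many cuts or with singular points elsewhere. We fix $\delta$ small enough for Lemma \ref{lemphi} below, and define the weighted characteristic polynomial by
\begin{align*}
\text{(soft)}\quad D(t)&=e^{-\frac n2(V(a)+v(\xi-a))}\prod_{\lambda_j\le a+\delta}(\xi-\lambda_j)\prod_{\lambda_j>a+\delta}(\lambda_j-\xi),&&\xi=a+t/s,\\
\text{(hard)}\quad D(t)&=e^{-\frac n2V(0)}\prod_j(\lambda_j-\xi),&&\xi=-t/s.
\end{align*}
For analytic $V$ this is $\pm(1+o(1))e^{-nV(\xi)/2}\det(\xi-M)$. The sign cancels in even products. In odd products it removes the parity of the number of eigenvalues in the cuts to the right of $a$. For $t\in\Omega:=\{t\in\C:-t\notin\J\}$, powers of $D(t)$ are defined by taking the principal logarithm of each linear factor. For real $\alpha$ we normalize by
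\[
\cN_N(\alpha)=\big\langle|D(\ii)|^\alpha\big\rangle .
\]

The $\beta$-deformed matrix Airy function of \cite{DL} is
\[
\Ai^{(\beta/2)}(t_1,\dots,t_k)=\frac1{(2\pi)^k}\int_{\R^k}e^{\frac\ii3\sum w_r^3}\,|\Delta(w)|^{4/\beta}\,{}_0\mathcal F_0^{(\beta/2)}(t;\ii w)\,\dd w .
\]
Here $\Delta$ is the Vandermonde determinant. The functions ${}_0\mathcal F_0^{(\beta/2)}$ and ${}_0F_1^{(\beta/2)}$ are the hypergeometric series in Jack polynomials \cite[\S2]{DL}. For $\beta=2$ the integral is Kontsevich's, up to an elementary factor.

\begin{shaded}
\begin{theorem}\label{thmsoft}
Let $\beta>0$ and let $a$ be a regular soft edge.
\begin{enumerate}
\item[(i)] Let $\alpha_1,\dots,\alpha_k\in\C$ have a real sum $\alpha$. There is a function $F$ that does not depend on $V$ such that, locally uniformly on $\Omega^k$,
\begin{equation}\label{main}
\frac1{\cN_n(\alpha)}\Big\langle\prod_{r=1}^kD(t_r)^{\alpha_r}\Big\rangle=F(t_1,\dots,t_k;\alpha_1,\dots,\alpha_k)+O(n^{-\eps/400}).
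\end{equation}
\item[(ii)] For every $k\ge1$ there is a constant $c_{\beta,k}\ne0$ such that, locally uniformly on $\C^k$,
\[
\lim_{n\to\infty}\frac1{\cN_n(k)}\Big\langle\prod_{r=1}^kD(t_r)\Big\rangle=c_{\beta,k}\,\Ai^{(\beta/2)}(t_1,\dots,t_k).
\]
\item[(iii)] For every $m\in\Z$ there is a constant $\kappa_m>0$ that does not depend on $V$ such that
\begin{equation}\label{norm}
\cN_n(m\beta)=(\kappa_m+o(1))\,s^{m(1+\nu)+\beta m(m-1)/2}\,\frac{Z_{n+m}}{Z_n}.
\end{equation}
\end{enumerate}
\end{theorem}
\end{shaded}

\begin{shaded}
\begin{theorem}\label{thmhard}
Let $\beta>0$, $\nu>-1$, and let $0$ be a regular hard edge. Then \eqref{main} and \eqref{norm} hold, with other $F$ and $\kappa_m>0$ that depend on $\nu$ but not on $V$. For every $k\ge1$ there is $c_{\beta,\nu,k}\neq0$ such that, locally uniformly on $\C^k$,
\[
\lim_{n\to\infty}\frac1{\cN_n(k)}\Big\langle\prod_{r=1}^kD(t_r)\Big\rangle=c_{\beta,\nu,k}\;{}_0F_1^{(\beta/2)}\Big(\tfrac2\beta(\nu+k);t_1,\dots,t_k\Big).
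\]
\end{theorem}
\end{shaded}

\begin{remark}
Take $\beta=2$ and $k=2m$ in Theorem \ref{thmsoft}. The limit is independent of $V$, so it equals its Gaussian value:
\[
\lim_{n\to\infty}\frac{s^{-m^2}}{h_n\cdots h_{n+m-1}}\Big\langle\prod_{r=1}^{2m}D(t_r)\Big\rangle=\frac{\det[K_{\Ai}(t_r,t_{m+r'})]_{r,r'=1}^m}{\Delta(t_1,\dots,t_m)\,\Delta(t_{m+1},\dots,t_{2m})},
\]
where $K_\Ai$ is the Airy kernel. This is \cite[Theorem 1.1]{BC}, now under the assumptions \eqref{soft}.\footnote{In \cite{BC} the power of $s$ is printed with the opposite sign. For $m=1$ the average divided by $h_n$ is the Christoffel--Darboux kernel, which fixes the sign as above.} Likewise, the two limits of \cite[Theorem 1.2]{BC} correspond to $m>0$ and $m<0$ in Theorem \ref{thmhard}.
\end{remark}

We rescale the particles by $x=s(a-\lambda)$ at a soft edge and $x=s\lambda$ at a hard edge. Those with $x\ge-s\delta$ (at a hard edge, all of them) are labelled $x_1<x_2<\cdots$.

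\begin{corollary}\label{corpp}
At a regular edge, for every $\beta>0$ and $m\geq1$, the vector $(x_1,\dots,x_m)$ converges in law to the same limit as in the Gaussian ensemble (soft edge) or the Laguerre ensemble (hard edge). The $m$-point correlation function of the rescaled particles, divided by the weight $\prod_r x_r^\nu$, converges locally uniformly to a limit that does not depend on $V$.
\end{corollary}

These limits in law are described by the stochastic Airy and Bessel operators \cite{RRV,RR}. The order of the error in \eqref{soft} is sharp: Proposition \ref{sharp} shows that universality fails for $\eps=0$. On the other hand, we make no claim of optimality for the rate in \eqref{main}, and we do not evaluate $\cN_n(\alpha)$ for $\alpha\notin\beta\Z$.

The proof has two parts. First, we show that for \emph{every} H\"older potential the number of particles in any interval is known up to $O(\log^2n)$. Finer estimates are available for regular one-cut analytic potentials \cite{BMP}. Our argument combines an identity for random Lagrange polynomials, used by Ameur for planar Coulomb gases \cite{Am}, with ideas from the discrepancy theorems of Blatt and Totik \cite{Bl,To}. Second, we condition on all but a few particles near the edge, as in \cite{BEY}. The conditional law is monotone in the boundary data, so it can be squeezed between two small translates (or dilates) of the corresponding law for another potential. Arguments of this kind are familiar for Gibbsian line ensembles \cite{CH,AH}. Exact formulas are needed only to identify the limits.

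\section{Finite $n$ estimates and their limit via monotonicity}

From now on $N-n$ is bounded, $n$ is large, and $C,c$ are positive constants that do not depend on $n$. The first result needs no assumption on the edge.

\begin{proposition}[Rigidity]\label{rig}
Multiply the density \eqref{ens} by $\prod_jW(\lambda_j)$ and normalize, where
\[
(n(1+|\lambda|))^{-A}\le W(\lambda)\le(n(1+|\lambda|))^A
\]
for a fixed $A$. With probability at least $1-n^{-3}$,
\begin{equation}\label{rigeq}
\max_j\phi(\lambda_j)\le C\,\frac{\log n}n,\qquad \sup_{I\text{ interval}}\big|\#\{j:\lambda_j\in I\}-n\mu(I)\big|\le C\log^2n .
\end{equation}
The constant, and the threshold for $n$, depend on $W$ only through $A$.
\end{proposition}

\begin{proof}
\emph{Step 1: regularity of $\mu$.} Let $\theta\in(0,1)$ be a H\"older exponent of $V$ near $\cS$, and suppose first that $\J=\R$. For $x\in\cS$, \eqref{EL} and the logarithmic growth of $g$ give $g(y)-g(x)\le C|y-x|^\theta$ for all real $y$. Since $g$ is the Poisson integral of its values on $\R$,
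\[
\tfrac{\log2}2\,\mu([x-\eta,x+\eta])\le\tfrac12\int\log\Big(1+\frac{\eta^2}{(x-y)^2}\Big)\mu(\dd y)=g(x+\ii\eta)-g(x)\le C\eta^\theta .
\]
If $\J=[0,\infty)$, apply this to the symmetric lift of $\mu$ under $y\mapsto y^2$. Its potential $g(y^2)/2$ satisfies \eqref{EL} for the field $V(y^2)/2$. In both cases, after decreasing $\theta$,
\begin{equation}\label{holder}
\mu(I)\le C|I|^\theta,\qquad 0\le g(x+\ii\eta)-g(x)\le C\eta^\theta
\end{equation}
for all intervals $I$ and all real $x$. The second bound follows from the first by the integral formula above.

\emph{Step 2: Lagrange polynomials.} Put $d=N-1$, $p(z)=\prod_j(z-\lambda_j)$ and $p_j(z)=p(z)/(z-\lambda_j)$. For a polynomial $q$ of degree $d$ let $\|q\|=\max_\cS|q|e^{-dg}$. The maximum principle for $\log|q|-dg$ outside $\cS$ gives the Bernstein--Walsh inequalities
\begin{equation}\label{BW}
|q(z)|\le\|q\|\,e^{dg(z)}\quad(z\in\C),\qquad \|q\|\ge1\ \text{ if $q$ is monic}.
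\end{equation}
Let $\sigma(\dd\lambda)=W(\lambda)\lambda^\nu\dd\lambda$ on $\J$, and
\[
\Pi_j(\lambda)=\frac{p_j(\lambda)e^{-nV(\lambda)/2}}{p_j(\lambda_j)e^{-nV(\lambda_j)/2}} .
\]
Replacing $\lambda_j$ by $\lambda$ multiplies the density with respect to $\sigma^{\otimes N}$ by $|\Pi_j(\lambda)|^\beta$. Hence, by Fubini's theorem, with $A'=A+|\nu|+2$,
\[
\E\Big[(1+|\lambda_j|)^{-A'}\int|\Pi_j|^\beta\dd\sigma\Big]=\int(1+|\lambda|)^{-A'}\sigma(\dd\lambda)\le Cn^A .
\]
So with probability at least $1-n^{-3}$ we have $\int|\Pi_j|^\beta\dd\sigma\le n^C(1+|\lambda_j|)^{A'}$ for all $j$. The rest of the proof is deterministic on this event.

Let $y\in\cS$ and $I=[y,y+n^{-1/\theta}]$. On $I$ the function $nV$ varies by $O(1)$. By Markov's inequality for derivatives of polynomials, $|p_j|\ge\frac12\max_I|p_j|$ on a subinterval of length $|I|/(4d^2)$. This subinterval has $\sigma$-measure at least $n^{-C}$. Therefore $|\Pi_j(y)|\le n^C(1+|\lambda_j|)^C$. By \eqref{EL} and the boundedness of $n-d$,
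\begin{equation}\label{lag}
\|p_j\|\le n^C(1+|\lambda_j|)^C\,e^{-n\phi(\lambda_j)/2}\,|p_j(\lambda_j)|\,e^{-dg(\lambda_j)} .
\end{equation}
Comparing with \eqref{BW} at $z=\lambda_j$, we get $n\phi(\lambda_j)\le C\log n+C\log(1+|\lambda_j|)$. Since $\phi(x)/\log|x|\to\infty$, all $\lambda_j$ lie in a fixed interval $[-R,R]\supset\cS$, and the first bound in \eqref{rigeq} follows.

\emph{Step 3: a two-sided bound for $p$.} Fix $\eta=n^{-C_0}$ with $n(n\eta)^\theta\le1$, and let
\[
U=\{z:\eta\le\operatorname{dist}(z,[-R,R])\le4\}.
\]
Let $Q$ be the monic polynomial of degree $d$ whose zeros are the quantiles of $\mu$, so that their counting function differs from that of $d\mu$ by at most $1$. Integration by parts gives
\[
\big|\log|Q(z)|-dg(z)\big|\le\int_{-R}^R\frac{\dd y}{|z-y|}\le C\log n,\qquad z\in U.
\]
As $|Q(x)|\le|Q(x+\ii\eta)|$, \eqref{holder} yields $|Q|\le n^Ce^{dg}$ on $[-R,R]$. By \eqref{lag} and $\|p_j\|\ge1$ we also have $|p_j(\lambda_j)|\ge n^{-C}e^{dg(\lambda_j)}$. So the coefficients in
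\[
\frac{Q(z)}{p(z)}=\sum_j\frac{Q(\lambda_j)}{p_j(\lambda_j)}\,\frac1{z-\lambda_j}
\]
are at most $n^C$ in modulus, and $|p|\ge n^{-C}|Q|$ on $U$.

These coefficients add up to $1$, so $|p_j(\lambda_j)|\le N|Q(\lambda_j)|$ for some $j$. For this $j$, \eqref{lag} gives $\|p_j\|\le n^C$, and \eqref{BW} then bounds $p$ from above. We conclude that $u=\log|p|-Ng$ satisfies $|u|\le C\log n$ on $U$.

\emph{Step 4: counting.} Since $u$ is harmonic, $|\nabla u(z)|\le C\log n/\operatorname{dist}(z,[-R,R])$ whenever this distance is between $2\eta$ and $2$. The conjugate function
\[
\tilde u(z)=\sum_j\arg(z-\lambda_j)-N\int\arg(z-y)\,\mu(\dd y)
\]
vanishes at $R+1$. For $|x|\le R+1$, integrate its gradient along the polygon with vertices $R+1$, $R+1+\ii$, $x+\ii$, $x+2\ii\eta$. This gives $|\tilde u(x+2\ii\eta)|\le C\log^2n$.

For $|\lambda-x|\ge n\eta$ we have $\arg(x+2\ii\eta-\lambda)=\pi\mathbf 1_{\lambda>x}+O(1/n)$. By \eqref{holder}, $N\mu$ gives mass $O(1)$ to intervals of length $O(n\eta)$. Hence
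\[
\#\{\lambda_j>x+n\eta\}-C\log^2n\le N\mu((x,\infty))\le\#\{\lambda_j>x-n\eta\}+C\log^2n .
\]
Applying this at $x\pm n\eta$ proves the second bound in \eqref{rigeq}.
\end{proof}

\subsection{Localization near the edge of the spectrum}

\begin{lemma}\label{lemphi}
At a regular soft edge, $v=2\int\frac{\mu(\dd\lambda)}{a-\lambda}$. If $\delta$ is small enough, then $\phi(a+x)\ge cx^{3/2}$ for $0\le x\le\delta$.
\end{lemma}

\begin{proof}
Put $y=a-\lambda$ and $v_0=2\int y^{-1}\dd\mu$. The integral converges absolutely by \eqref{soft}, and
\[
g(a+x)-g(a)-\tfrac12v_0x=\int\big(\log|1+x/y|-x/y\big)\,\dd\mu .
\]
The part of $\mu$ outside $[a-\delta,a]$ contributes $O(x^2)$. For $x>0$, integration by parts shows that the right side equals
\[
-\int_0^\delta\frac{x^2\,\mu([a-y,a])}{y^2(x+y)}\,\dd y+O(x^2)=-\tfrac23(C_Vx)^{3/2}+O(x^{3/2+\eps}).
\]
For $y>0$, the mean of $|\log|1+x/y|-x/y|$ over $x\in[-2r,-r]$ is at most $C\min(r/y,r^2/y^2)$, whose $\mu$-integral is $O(r^{3/2})$. So the means of $\phi(a+x)$ over $\pm[r,2r]$ are $\pm\frac32r(v-v_0)+O(r^{3/2})$. Since $\phi\ge0$, we get $v=v_0$. Then $\phi(a+x)=\frac43(C_Vx)^{3/2}+O(x^{3/2+\eps})$ for $x>0$.
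\end{proof}

We treat the two edges together. Set
\[
K=\lfloor n^{\eps/100}\rfloor,\qquad L=K^{18},\qquad\Lambda=\log^3n,\qquad b=\frac{nv}{2s},
\]
and write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\Lambda^CY$. The remaining notation depends on the edge:
\[
\begin{array}{c|c|c|c|c}
&\gamma_j&I_j&B&T_hx\\\hline
\text{soft}&(3\pi j/2)^{2/3}&\{x:|x-\gamma_j|\le\Lambda j^{-1/3}\}&\frac2\pi\sqrt{\gamma_L}&x+h\\[2pt]
\text{hard}&(\pi j/2)^2&\{x\ge0:|\sqrt x-\sqrt{\gamma_j}|\le\Lambda\}&0&e^hx
\end{array}
\]
Let $\cI=I_1\times\dots\times I_K$, let $T_h$ act on each coordinate, and equip $\J^K$ with the metric
\[
\varrho(x,x')=\sum_{j\le K}|\arctan x_j-\arctan x_j'| .
\]
For $j\ge\Lambda$ we have $x\ge c\gamma_j$ on $I_j$. There $\osc_{I_j}\arctan\le C\Lambda j^{-5/3}$, and $\arctan T_hx-\arctan x\le Chj^{-4/3}$ for $0\le h\le1$. For $j<\Lambda$ these two quantities are at most $\pi$ and $Ch$. Consequently
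\begin{equation}\label{geom}
\operatorname{diam}_\varrho\cI\prec1,\qquad\sum_{j>K}\osc_{I_j}\arctan\prec K^{-2/3},\qquad\varrho(x,T_hx)\prec h\quad(x\in\cI).
\end{equation}

The object to be studied is the random entire function $\psi(t)=D(t)/|D(\ii)|$. For $t\in\Omega$,
\begin{equation}\label{psi}
\log\psi(t)=\sum_x\fl_t(x)-bt,\qquad\fl_t(x)=\Log(\pm(t+x))-\log|\ii+x| .
\end{equation}
The sum runs over all rescaled particles, and the minus sign is used only when $x<-s\delta$.

Call $t$ \emph{admissible} if $|t|\le\Lambda^3$ and $\operatorname{dist}(-t,\J)\ge\Lambda^{-1}$. In that case $|\fl_t|\le C\log\Lambda$ and $1+|x|\prec|t+x|$ on $\J$. With the plus sign in \eqref{psi},
\begin{equation}\label{der}
\fl_t'(x)=\frac{1-tx}{(t+x)(1+x^2)}\prec\frac1{1+x^2} .
\end{equation}

A \emph{tilted ensemble} is obtained by reweighting \eqref{ens} by
\begin{equation}\label{tilt}
|D(\ii)|^\alpha\exp\Big(\Re\sum_{r=1}^k\alpha_r\log\psi(t_r)\Big).
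\end{equation}
Here $\alpha\in\R$ and $\alpha_r\in\C$ range over a bounded set, and the $t_r$ are admissible. This amounts to inserting the one-particle weight
\[
W(x)=|\ii+x|^\alpha\exp\Big(\Re\sum_r\alpha_r\fl_{t_r}(x)\Big),
\]
to which Proposition \ref{rig} applies. All estimates below are uniform in these parameters.

Let $\sum'$ denote the sum over all rescaled particles other than $x_1,\dots,x_L$. Let $\cG$ be the event that
\begin{equation}\label{good}
x_j\in I_j\quad(1\le j\le L),\qquad\Big|\sum{}'\frac1x-b+B\Big|+\sum{}'\frac1{x^2}\le\Lambda L^{-1/3}.
\end{equation}

\begin{lemma}\label{lemgood}
In a tilted ensemble, $\cG$ has probability at least $1-n^{-3}$. On $\cG$,
\begin{equation}\label{far}
\sum{}'\Log(1+t/x)-bt=-Bt+O\big(\Lambda(1+|t|)^2K^{-6}\big),\qquad|t|\le\gamma_L/4,
\end{equation}
and for admissible $t$,
\begin{equation}\label{rep}
\log\psi(t)=\sum_{j\le K}\fl_t(x_j)+\sum_{K<j\le L}\fl_t(\gamma_j)-Bt+O_\prec(K^{-2/3}).
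\end{equation}
The same holds, with the same $K,L,\Lambda$ and with probability at least $1-n'^{-3}$, for an ensemble with parameter $n'\in[n,n^2]$ and its own $s$ and $b$.
\end{lemma}

\begin{proof}
Assume \eqref{rigeq}, and let $\hat\mu$ be the image of $n\mu$ in the variable $x$.

At a soft edge, $\hat\mu$ has no mass in $[-s\delta,0)$. For all $y\geq0$ we have $\hat\mu([0,y])\le Cy^{3/2}$ and
\[
\hat\mu([0,y])=\tfrac2{3\pi}y^{3/2}+O(y^{3/2+\eps}s^{-\eps}).
\]
The error is $O(1)$ for $y\le2\gamma_L$, because $L\le n^{0.18\eps}$. Lemma \ref{lemphi} and \eqref{rigeq} give $x_1\ge-C(\log n)^{2/3}$ and
\[
\big|\tfrac2{3\pi}(x_j)_+^{3/2}-j\big|\le C\log^2n,\qquad j\le L.
\]
Since $|w^{2/3}-j^{2/3}|\le|w-j|j^{-1/3}$ for $w\ge0$, and since $x_j<0$ forces $j\le C\log^2n$, it follows that $x_j\in I_j$.

For $y\ge\gamma_L/2$ there are at most $Cy^{3/2}$ particles in $[0,y]$. Thus
\[
\sum{}'x^{-2}\le C\gamma_L^{-1/2}+N(s\delta)^{-2}\le CL^{-1/3}.
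\]
The function equal to $1/x$ outside $[-s\delta,x_L]$, and to $0$ inside, has total variation $O(1/\gamma_L)$. Lemma \ref{lemphi} says that $\int x^{-1}\dd\hat\mu=b$. Integrating by parts and using \eqref{rigeq}, we get
\[
\sum{}'\frac1x=b-\int_0^{x_L}\frac{\hat\mu(\dd x)}x+O(\Lambda/\gamma_L)=b-B+O(\Lambda L^{-2/3}).
\]

At a hard edge, $\hat\mu([0,y])=\frac2\pi\sqrt y+O(1)$ for $y\le2\gamma_L$, and $\hat\mu([0,y])\le C\sqrt y$ for all $y$. Hence $x_j\in I_j$ for $j\le L$, and $\sum'x^{-1}+\sum'x^{-2}\le C/L$. This proves \eqref{good} in both cases.

On $\cG$ all particles in $\sum'$ satisfy $|x|\ge\gamma_L/2$, so \eqref{far} follows by Taylor expansion. For these particles $\fl_t(x)=\Log(1+t/x)-\frac12\log(1+x^{-2})$. For $K<j\le L$ we replace $x_j$ by $\gamma_j$, using \eqref{der} and \eqref{geom}. This gives \eqref{rep}.

For the last assertion, note that $\log n'\le2\log n$ and that the errors involving $s$ do not increase.
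\end{proof}

\subsection{Comparison of two potentials}

We use the Holley--Preston inequality \cite{Pr}, in the form of \cite[Theorem 2.2]{KR}. Let $q,\tilde q$ be probability densities on $\R^K$ such that
\begin{equation}\label{holley}
q(x)\,\tilde q(x')\le q(x\wedge x')\,\tilde q(x\vee x')\qquad\text{for all }x,x',
\end{equation}
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. Then $\int Fq\le\int F\tilde q$ for every bounded function $F$ that is nondecreasing in each coordinate.

\begin{proposition}[Comparison]\label{comp}
Consider two ensembles with data $(V,n,N)$ and $(V',n',N')$, where $n\le n'\le n^2$. Suppose that they have the same $\beta,\nu$, regular edges of the same type with exponent $\eps$, and the same parameters in the tilt \eqref{tilt}. If $f:\J^K\to\R$ is $1$-Lipschitz for $\varrho$, then
\[
\E[f(x_1,\dots,x_K)\mid\cG]-\E'[f(x_1,\dots,x_K)\mid\cG']\prec K^{-1/3}.
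\]
\end{proposition}

\begin{proof}
\emph{The conditional law.} Condition on $\cG$ and on all particles except $x_1,\dots,x_K$. Write $y_j=x_j$ for $K<j\le L$. On $\cI$ we have $|x_j|\le CK^2$. By \eqref{soft} or \eqref{hard},
\[
-\tfrac n2V(\lambda)=-\tfrac n2V(a)+bx+O(K^4n^{-2\eps/3})\qquad\text{for }|x|\le CK^2 .
\]
Combine this with \eqref{far} at $t=-x_j$, and sum over $j\le K$. The total error is $O(K^5n^{-2\eps/3}+\Lambda/K)\prec1/K$. So the conditional density of $(x_1,\dots,x_K)$ is $1+O_\prec(1/K)$ times the probability density
\begin{equation}\label{model}
q_y(x)\ \propto\ \mathbf 1_\cI(x)\prod_{j<l\le K}(x_l-x_j)_+^\beta\ \prod_{j\le K}\Big[W(x_j)\,x_j^\nu\,e^{\beta Bx_j}\prod_{K<l\le L}(y_l-x_j)_+^\beta\Big].
\end{equation}
This expression is the same for the two ensembles. The oscillation of $f$ on $\cI$ is $\prec1$ by \eqref{geom}. It is therefore enough to prove
\begin{equation}\label{goal}
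\int fq_y-\int fq_{y'}\prec K^{-1/3}
\end{equation}
for any $y,y'\in I_{K+1}\times\dots\times I_L$ for which \eqref{model} is not identically zero.

\emph{Monotonicity.} Let $h=2\Lambda K^{-1/3}$. At both edges, the definition of $I_l$ gives $y_l\le T_hy'_l$ for $K<l\le L$. Define $q^\circ$ like $q_{y'}$, but with $W\circ T_h$ in place of $W$, and let $\tilde q$ be its image under $T_h$.

At a soft edge, differences are invariant under $T_h$, while $e^{\beta Bx}$ changes by a constant factor. At a hard edge $B=0$, and the differences and $x^\nu$ are homogeneous. In both cases $\tilde q$ is given by \eqref{model}, with the \emph{same} $W$, with $T_h\cI$ in place of $\cI$, and with $T_hy'$ in place of $y$.

We check \eqref{holley} for $q_y$ and $\tilde q$, factor by factor. The one-particle weights are equal on the two sides. If $x\in\cI$ and $x'\in T_h\cI$, then $x\wedge x'\in\cI$ and $x\vee x'\in T_h\cI$. The remaining factors satisfy
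\[
(w-z)_+(w'-z')_+\le(w\wedge w'-z\wedge z')_+\,(w\vee w'-z\vee z')_+ .
\]
Indeed, by symmetry only the case $z'\le z<w\le w'$ needs proof, and there the right side exceeds the left by $(w'-w)(z-z')$. For the factors involving $y_l$ we take $w=y_l\le w'=T_hy_l'$. Hence, for bounded nondecreasing $F$,
\begin{equation}\label{dom}
\int Fq_y\le\int(F\circ T_h)\,q^\circ .
\end{equation}

\emph{Restoring the weight.} Let $G(x)=\frac{\dd}{\dd\tau}\log W(T_\tau x)|_{\tau=0}$. Then $G'$ is the real part of a bounded linear combination of the functions $(t+x)^{-2}$ (soft edge) or $t(t+x)^{-2}$ (hard edge), with $t\in\{\ii,t_1,\dots,t_k\}$. So $G'\prec(1+x^2)^{-1}$. It follows that
\[
\sum_{j\le K}\log\frac{W(T_hx_j)}{W(x_j)}=\int_0^h\sum_{j\le K}G(T_\tau x_j)\,\dd\tau
\]
is $\varrho$-Lipschitz on $\cI$ with constant $\prec h$. By \eqref{geom} its oscillation on $\cI$ is $\prec h$, and so $q^\circ=(1+O_\prec(h))\,q_{y'}$.

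Now let $F$ be nondecreasing and $2$-Lipschitz for $\varrho$. Then \eqref{dom} and \eqref{geom} give $\int Fq_y\le\int Fq_{y'}+O_\prec(h)$. Exchanging $y$ and $y'$ gives the reverse inequality. Finally, $f=(f+H)-H$ with $H=\sum_{j\le K}\arctan x_j$, and both $f+H$ and $H$ are functions of this kind. This proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{cauchy}
Let $Y$ be one of the following random variables:
\begin{enumerate}
\item[(a)] a fixed Lipschitz function of $(\log\psi(t_1),\dots,\log\psi(t_k))$;
\item[(b)] a fixed Lipschitz function of $(\arctan x_1,\dots,\arctan x_m)$, set to $0$ if $x_m$ does not exist;
\item[(c)] the sum $\sum_x\chi(x)$, where $\chi$ is a fixed Lipschitz function with compact support.
\end{enumerate}
For fixed parameters in \eqref{tilt}, $\E Y$ converges as $n\to\infty$ to a limit that depends neither on $V$ nor on $N-n$. At every large $n$ for which the $t_r$ are admissible, $\E Y$ is within $Cn^{-\eps/400}$ of this limit, with $C$ independent of the $t_r$.
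\end{corollary}

\begin{proof}
In an ensemble with parameter $n'$ we always have $Y=O(n'^2)$, so the complement of $\cG$ contributes $O(1/n)$. On $\cG$ we have $Y=f(x_1,\dots,x_K)+O_\prec(K^{-2/3})$. The function $f$ is the same for the two ensembles of Proposition \ref{comp}, and is $\varrho$-Lipschitz with constant $\prec1$. In case (a) this follows from \eqref{rep} and \eqref{der}, and in the other cases it is immediate. Hence $|\E Y-\E'Y|\le n^{-\eps/400}$ for large $n$.

Take $V'=V$ and chain this bound along $n,n^2,n^4,\dots$, noting that admissible points stay admissible. The sequence $\E Y$ is therefore Cauchy, with the stated rate. Taking $n'=n$, any $V'$ and $N'$, and the smaller of the two exponents $\eps$, we see that the limit is universal.
\end{proof}

\section{The matrix Airy and Bessel functions}

We first prove \eqref{main} at both edges. Let $\E^\alpha$ be the expectation for the tilt $|D(\ii)|^\alpha$. Put $X=\sum_r\alpha_r\log\psi(t_r)$, and let $\E^{\alpha,\tau}$ be the expectation for the tilt $|D(\ii)|^\alpha e^{\tau\Re X}$. Differentiating $\log\E^\alpha e^{\tau\Re X}$ in $\tau$, we find
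\begin{equation}\label{interp}
\E^\alpha e^X=\exp\Big(\int_0^1\E^{\alpha,\tau}[\Re X]\,\dd\tau\Big)\cdot\E^{\alpha,1}\big[e^{\ii\Im X}\big].
\end{equation}
Corollary \ref{cauchy}(a) applies to both expectations on the right, uniformly in $\tau$. So $\E^\alpha e^X$ has a universal limit, with error $O(n^{-\eps/400})$ locally uniformly on $\Omega^k$. This holds for all $\alpha_r\in\C$. When $\sum_r\alpha_r=\alpha$, the quantity $\E^\alpha e^X$ is the left side of \eqref{main}, which is thus proved.

The next lemma allows the points to lie on the spectrum.

\begin{lemma}\label{entire}
Under $\E^\alpha$, the function $\psi$ converges in law, for the topology of locally uniform convergence on $\C$, to a random entire function $\psi_\alpha$. Its law depends neither on $V$ nor on $N-n$, and $|\psi_\alpha(\ii)|=1$. For all $q,R>0$ the moments $\E^\alpha\sup_{|t|\le R}|\psi(t)|^q$ are bounded as $n\to\infty$.
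\end{lemma}

\begin{proof}
The zeros of $\psi$ and the number $b$ are real, so $|\psi(t)|$ increases with $|\Im t|$. By \eqref{interp}, $\E^\alpha|\psi(t)|^q$ is therefore bounded on compact subsets of $\C$. Subharmonicity of $|\psi|^q$ gives the bound for the supremum, and Montel's theorem gives tightness.

Since $\log\psi(\bar t)=\overline{\log\psi(t)}$, formula \eqref{interp} shows that all joint Laplace and Fourier transforms of the real and imaginary parts of the $\log\psi(t_r)$, $t_r\in\Omega$, have universal limits. These determine the law of any subsequential limit.
\end{proof}

By uniform integrability, at both edges,
\begin{equation}\label{prodlim}
\frac1{\cN_n(k)}\Big\langle\prod_{r=1}^kD(t_r)\Big\rangle\longrightarrow F_k(t):=\E\prod_{r=1}^k\psi_k(t_r)
\end{equation}
locally uniformly on $\C^k$. The limit $F_k$ is entire and does not depend on $V$. Formula \eqref{norm} is proved in Appendix \ref{app}, so it remains to identify $F_k$.

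\subsection{Proof of Theorem \ref{thmsoft}}

We first show that $F_k\not\equiv0$, which is not obvious for odd $k$. Take a large $n$ and the admissible point $t=\Lambda^2+\ii$, and let $X=k\log\psi(t)$. On $I_j$ the derivative of $\arg(t+x)$ is $O((\Lambda^2+\gamma_j)^{-2})$. By \eqref{rep}, the oscillation of $\Im X$ on $\cG$ is at most
\[
C\sum_{j\ge1}\frac{\Lambda j^{-1/3}}{(\Lambda^2+j^{2/3})^2}+O_\prec(K^{-2/3})\le\frac C\Lambda .
\]
Thus $|\E^{k,1}e^{\ii\Im X}|\ge1/2$ at this $n$. Now freeze $t$ and let the size of the ensemble tend to infinity. By Corollary \ref{cauchy}, the limit of this expectation has modulus at least $1/2-Cn^{-\eps/400}>0$. The first factor in \eqref{interp} has a positive limit. Hence $F_k(t,\dots,t)\ne0$.

To compute $F_k$ we take $V(\lambda)=\lambda^2/2$, for which $a=2$ and $s=n^{2/3}$. In this normalization, \cite[Theorem 1.1]{DL} states that there are constants $\Phi_n\neq0$ such that, for $t\in\R^k$ and $\xi_r=2+t_r/s$,
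\[
\Phi_n^{-1}\Big\langle\prod_{r=1}^ke^{-nV(\xi_r)/2}\det(\xi_r-M)\Big\rangle\longrightarrow\Ai^{(\beta/2)}(t),
\]
and the limit is not identically zero.

Up to a deterministic factor $1+o(1)$, the product inside the brackets equals $\prod_rD(t_r)$, except when some $\lambda_j>2+\delta$. On that event we use $|D(t_r)|\le|D(t_r+\ii)|$ and apply Proposition \ref{rig} to the tilt $\prod_r|D(t_r+\ii)|$. Together with \eqref{interp}, this shows that the event contributes $o(\cN_n(k))$.

Comparison with \eqref{prodlim}, at a point where $\Ai^{(\beta/2)}\neq0$, shows that $\Phi_n/\cN_n(k)$ has a limit $c_{\beta,k}$. Hence $F_k=c_{\beta,k}\Ai^{(\beta/2)}$ on $\R^k$, and on $\C^k$ by analytic continuation. Since $F_k\not\equiv0$, the constant is not zero. \qed

\begin{proposition}[Sharpness]\label{sharp}
Let $V(\lambda)=\lambda^2/2+(\lambda-2)_+^{3/2}$. Then \eqref{soft} holds at $a=2$ with $\eps=0$. For every $\beta>0$, the limit law of $x_1$ differs from the Gaussian one, and the averages in \eqref{main} do not all converge to their Gaussian limits.
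\end{proposition}

\begin{proof}
We have raised the Gaussian potential only outside $[-2,2]$, so $\mu$ is still the semicircle law. The ensemble is the Gaussian one reweighted by
\[
w=\exp\Big(-\frac\beta2\sum_x(-x)_+^{3/2}\Big)\in(0,1].
\]
By \cite{RRV}, the lowest rescaled Gaussian particles converge jointly to a sequence tending to $+\infty$, whose first term gives positive probability to each open half-line. So the reweighted particles converge to that process reweighted by $w$. Since $w=1$ when $x_1\ge0$ and $w<1$ otherwise, the limiting probability of $x_1<0$ is strictly smaller than in the Gaussian case.

Suppose that all the averages in \eqref{main} with $\alpha=0$ had their Gaussian limits, locally uniformly. As $\log\psi(\ii)+\log\psi(-\ii)=0$, the condition $\sum_r\alpha_r=0$ is no restriction on $X$. The proof of Lemma \ref{entire} would then show that $\psi$ has the Gaussian limit in law. By Hurwitz's theorem so would its zero set, which is a contradiction.
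\end{proof}

\subsection{Proof of Theorem \ref{thmhard}}

For $t_r>0$ the variable $X=\sum_r\log\psi(t_r)$ is real, so \eqref{interp} gives $F_k(t)>0$. To compute $F_k$ we take $V(\lambda)=\lambda$, for which $s=n^2$. By \cite[Theorem 1.3]{DL}, there are constants $\Phi_n\ne0$ such that, for real $t_r$,
\[
\Phi_n^{-1}\Big\langle\prod_{r=1}^k\prod_{j=1}^n(\lambda_j+t_r/n^2)\Big\rangle\longrightarrow{}_0F_1^{(\beta/2)}\Big(\tfrac2\beta(\nu+k);t\Big).
\]
The right side equals $1$ at $t=0$. Comparison with \eqref{prodlim} shows that $F_k$ is a constant multiple of it, and the constant is not zero. \qed

\subsection{Proof of Corollary \ref{corpp}}

The first statement follows from Corollary \ref{cauchy}(b) with no tilt, and from the convergence in the Gaussian and Laguerre ensembles \cite{RRV,RR}.

For the second, the $m$-point correlation function at $z_1,\dots,z_m\in\J$ equals
\[
(1+o(1))\,\frac{Z_{n-m}\,\cN_{n-m}(m\beta)}{Z_n\,s^{m(1+\nu)+\beta m(m-1)/2}}\ |\Delta(z)|^\beta\prod_rz_r^\nu\ \E^{m\beta}\prod_r|\psi(-z_r)|^\beta ,
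\]
locally uniformly, where the expectation refers to $n-m$ particles. The fraction tends to $\kappa_m$ by Appendix \ref{app}. The expectation converges locally uniformly by Lemma \ref{entire}. \qed

\appendix
\section{The normalization constants}\label{app}

We prove \eqref{norm} at both edges, for any $N$ with $N-n$ bounded. Subscripts indicate the number of particles.

Let $\chi\ge0$ be Lipschitz with compact support, and equal to $1$ on $[-T,T]$. Single out one of $N+1$ particles, with rescaled position $x$ in the support of $\chi$. It contributes the factor $(|\ii+x|/s)^\alpha$ to $|D(\ii)|^\alpha$. By \eqref{soft} or \eqref{hard}, its weight and its interaction with the other particles give
\[
\lambda^\nu e^{-\beta nV(\lambda)/2}\prod_{j\le N}|\lambda-\lambda_j|^\beta=(1+o(1))\,(x/s)^\nu\,|D(-x)|^\beta ,
\]
where $D$ is built from those $N$ particles. Therefore
\begin{multline}\label{rec}
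Z_{N+1}\,\cN_{N+1}(\alpha)\ \E^\alpha_{N+1}\sum_x\chi(x)\\
=(1+o(1))\,s^{-1-\nu-\alpha}\,Z_N\,\cN_N(\alpha+\beta)\int_\J\chi(x)\,x^\nu\,|\ii+x|^\alpha\ \E_N^{\alpha+\beta}|\psi(-x)|^\beta\,\dd x .
\end{multline}

By Lemma \ref{entire} the integral has a universal limit. This limit is positive, because $\psi_{\alpha+\beta}$ is almost surely not identically zero.

By Corollary \ref{cauchy}(c) the expectation on the left also has a universal limit. To see that it is positive for large $T$, apply Corollary \ref{cauchy}(b) to $Y=\cos\arctan x_1$. On $\cG$ we have $Y\ge c\Lambda^{-2}$. Hence the limit of $\E^\alpha Y$ is at least $c\Lambda^{-2}-Cn^{-\eps/400}$ for every large $n$, and so it is positive. It follows that $|x_1|\le T$ with probability bounded away from zero, once $T$ is large enough.

So there is a constant $\kappa(\alpha)>0$, independent of $V$ and of $N-n$, such that
\[
Z_N\,\cN_N(\alpha+\beta)=(\kappa(\alpha)+o(1))\,s^{1+\nu+\alpha}\,Z_{N+1}\,\cN_{N+1}(\alpha).
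\]
Starting from $\cN_N(0)=1$, we iterate this relation upwards for $m>0$ and downwards for $m<0$. This gives
\[
\cN_N(m\beta)=(\kappa_m+o(1))\,s^{m(1+\nu)+\beta m(m-1)/2}\,Z_{N+m}/Z_N ,
\]
which is \eqref{norm} when $N=n$. \qed

\end{document}
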